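\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Ranks for transcendental $j$-invariant]{Abelian integrals, characteristic directions, and ranks of elliptic curves with transcendental $j$-invariant}
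\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Mordell--Weil rank of a non-constant elliptic curve over $\C(x)$ is bounded by an absolute constant when its $j$-invariant is a transcendental complex number. Equivalently, a complex elliptic curve not defined over $\overline{\Q}$ occurs with bounded multiplicity in the Jacobians of hyperelliptic curves of all genera.
\end{abstract}

\maketitle

\section{Introduction}

Elliptic curves over $\F_p(x)$ have unbounded rank. Tate and Shafarevich showed this with quadratic twists of one constant curve \cite{TS}, and Ulmer with non-isotrivial curves \cite{U1}. Over $\C(x)$ the question is an old open problem \cite{U2}. There are examples of rank $56$ \cite{St} and $68$ \cite{Sh}, while the upper bound from Hodge theory grows linearly with the degree of the discriminant.

For the quadratic twists of a constant curve $E$, the question asks how often $E$ can occur in a hyperelliptic Jacobian. It has been studied in this form in connection with ranks of twists \cite{RS} and with split Jacobians \cite{ES,Pa}. Multiplicity three is attained for a general $E$ \cite{RS}. Pirola proved that a very general abelian variety of dimension at least three contains no hyperelliptic curve \cite{Pi}, but this does not apply to $E^k$. The work of Lu and Zuo \cite{LZ} and of Chen \cite[Theorem 4.1]{Ch} on the Coleman--Oort conjecture bounds the multiplicity when the whole Jacobian moves along a Shimura curve. For an arbitrary complementary factor we know of no earlier bound independent of the genus, for any $E$.

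In this paper we settle the problem for every $E$ with transcendental $j$-invariant: the ranks of all its quadratic twists over $\C(x)$ are bounded by one absolute constant (Theorem \ref{main} and Corollary \ref{cor}). We do not compute the constant. The cases in which $j$ is an algebraic number or a non-constant function remain open.

The proof is by contradiction. In \S 2 we let $E$ vary and establish a height inequality for the derivatives of the abelian integrals. In \S 3 we deduce that many such integrals must satisfy a common partial differential equation of bounded order, with exactly two characteristic directions (Propositions \ref{dichotomy} and \ref{one}). In \S 4 we derive from it an Euler--Poisson--Darboux equation, whose local exponents contradict the Pl\"ucker formula.

Several ingredients are classical. Applying the Picard--Fuchs operator to incomplete integrals is Manin's idea \cite{Man}. The degree count for osculating spaces is in the spirit of \cite{SV}. The Euler--Poisson--Darboux equation and its hypergeometric solutions are treated in \cite{Da}.

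\section{Abelian integrals and heights}
\subsection{The theorem}

\begin{theorem}\label{main}
There is a constant $k_0$ such that
$$\rank\Hom(\Jac(C),E)\le k_0$$
for every complex elliptic curve $E$ with $j(E)\notin\overline{\Q}$ and every smooth connected double cover $C$ of $\PP^1$.
\end{theorem}

\begin{corollary}\label{cor}
Every non-constant elliptic curve over $\C(x)$ with $j$-invariant in $\C\setminus\overline{\Q}$ has rank at most $k_0$.
\end{corollary}
\begin{proof}
As $j\ne0,1728$, the curve is the twist of a constant curve $E$ by a quadratic extension $\C(C)/\C(x)$. Its points are the morphisms $C\to E$ that are odd under the involution of $C$. Modulo torsion they form $\Hom(\Jac(C),E)$.
\end{proof}

From now on we suppose that Theorem \ref{main} is false. Let $K$ be an algebraic closure of $\C(t)$, with derivation $\pa_t$, and let $E$ be the Legendre curve with parameter $t$. A counterexample can be spread out and specialized to $\overline{\Q(j)}$, and this field embeds in $K$ with $j\mapsto j(E)$. Specialization is injective on homomorphisms. We thus obtain a sequence of curves
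$$C:\ y^2=f(x),\qquad f\in K[x]\ \text{ monic and squarefree of even degree }N,$$
with $k$ independent maps to $E$, where $k\to\infty$. We suppress the index of the sequence.

Scale the invariant differential $\omega_E$ so that its Picard--Fuchs operator is $\pa_t^2-q$ with $q\in K$. We use three standard facts:
\begin{enumerate}
\item[(E1)] The Gauss--Manin derivative of $[\omega_E]$ is not a holomorphic class.
\item[(E2)] Over any finite extension of $\C(t)$, the projective monodromy group has finite index in $PSL_2(\Z)$, and the local monodromies are quasi-unipotent.
\item[(E3)] The operator $\pa_t^2-q$ is irreducible over $K$.
\end{enumerate}
The pullbacks of $\omega_E$ are the components of $p\,dx/y$, where $p\in K[x]^k$ has degree at most $N/2-2$. They are linearly independent over $K$, because $\mathrm{End}(E)=\Z$. In particular $N\to\infty$.

Let $\Omega$ be the full Picard--Vessiot closure of $K$. It is algebraically closed, its field of constants is $\C$, and every linear differential equation over $\Omega$ has a full set of solutions in $\Omega$. Its group $G$ of differential $K$-automorphisms maps onto the Galois group of each linear equation over $K$ \cite{Mag}. We write $H=\C\varpi_1+\C\varpi_2\subset\Omega$ for the kernel of $\pa_t^2-q$.

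\subsection{Local expansions}

The Picard--Fuchs equation gives a unique $w\in y^{-1}K(x)^k$ with $\pa_xw=(\pa_t^2-q)(p/y)$. We consider the system
\begin{equation}\label{z}
\pa_xz=p/y,\qquad(\pa_t^2-q)z=w,
\end{equation}
and put $\varphi=z/y$.

Let $\Sigma$ be a cover of the $x$-line over $K$, with degree $d$ and function field $L$. At a place $P$ over $x=a$ with ramification index $e$, we use the parameter $\pi=(x-a)^{1/e}$ and put $\dot a=\pa_ta$. Over $x=\infty$ we use $\pi=x^{-1/e}$ and $\dot a=0$. The derivation $\pa_P=\pa_t+\dot a\pa_x$ acts on $K((\pi))$ coefficientwise. We call $P$ a {\em Weierstrass place} if $f(a)=0$. A vector field $D$ is {\em tangent} at $P$ if $D\pi\in\pi K[[\pi]]$.

At every place, \eqref{z} has a solution in $\Omega[[\pi^{1/2}]]^k$. At a Weierstrass place we take the primitive that is odd in $(x-a)^{1/2}$. Elsewhere we adjust the constant of integration. Thus $\varphi$ is a power series in $x-a$ at every finite place, and is $x^{-N/2}$ times a power series in $1/x$ at infinity.

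Let $\mJ\subset L[\pa_x,\pa_t]$ be the left ideal of operators that annihilate $y^{-1}H$. It has codimension two and is generated by $y^{-1}\pa_xy$ and $y^{-1}(\pa_t^2-q)y$. For $R\in\mJ$, the vector $R\varphi$ therefore lies in $L^k$ and is independent of the local solution. We call an operator {\em regular} at $P$ if its coefficients are. The expansions above show:
\begin{equation}\label{reg}
\begin{split}
&\text{if $R\in\mJ$ is regular at $P$, then so is $R\varphi$,}\\
&\text{and so is $x^{N/2}R\varphi$ when $P$ lies over $\infty$.}
\end{split}
\end{equation}
We write $\xi,\zeta$ for the symbols of $\pa_x,\pa_t$. We put $s=x-a$ at a Weierstrass place and $s=1$ elsewhere.

\begin{lemma}\label{local}
(i) The operators $R_1=y^{-1}s\pa_xy$ and $R_2=y^{-1}(\pa_P^2-q)y$ belong to $\mJ$ and are regular at $P$. Their symbols are $s\xi$ and $(\zeta+\dot a\xi)^2$. In each degree $\ge2$, the ideal of $\mO_P[\xi,\zeta]$ generated by these symbols has colength $2$ at an unramified Weierstrass place, and colength $0$ at a non-Weierstrass place.

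(ii) Let $D=\pa_t+u\pa_x$ and $X$ be vector fields regular at an unramified Weierstrass place $P$, with $D$ tangent and $X$ not tangent. Then each $D^jX^i$ with $i\le b$ is congruent modulo $\mJ$ to an $\mO_P$-combination of $X^b$ and $DX^b$. At a non-Weierstrass place where $D$ is regular, every regular operator is congruent to an $\mO_P$-combination of $1$ and $D$.
\end{lemma}
\begin{proof}
Part (i) holds because $s\pa_x\log y$ and $\pa_P\log y$ are regular.

For (ii), apply the operators to $\varpi/y$ with $\varpi\in H$. The results lie in $s^{-b}y^{-1}(\mO_P\varpi+\mO_P\pa_t\varpi)$. The images of $X^b$ and $DX^b$ form a basis of this module, since $1/y$ has half-integral order and $Xs$ is a unit. At a non-Weierstrass place the same argument applies with $s=1$.
\end{proof}

\subsection{Heights}

We fix a non-principal ultrafilter on the sequence of curves. Limits and the symbols $O$, $o$ refer to it, and assertions about individual curves are meant for a set of indices in it. At first $\Sigma=\PP^1$. Later $\Sigma$ will have bounded degree $d$ and $o(N)$ branch points.

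Let $\F$ be the field of sequences of elements of $L$ of degree $O(N)$, modulo the ultrafilter. We call an element {\em small} if its degree is $o(N)$. The small elements form a differential subfield of $\F$. An operator is small if its coefficients are. {\em Almost all} places means all but $o(N)$ of them. A small function that vanishes at a positive proportion of the Weierstrass places is zero. From \eqref{reg} we get
\begin{equation}\label{small}
R\varphi=0\quad\text{for every small }R\in\mJ,
\end{equation}
since otherwise a component of $R\varphi$ would have more zeros than poles. This remains true after extending scalars from $K$ to $\Omega$.

Put $\mD=\F[\pa_x,\pa_t]$, and write $\mJ$ also for the corresponding ideal of $\mD$. Define
$$\mI=\{R\in\mJ\mid R\varphi=0\},\qquad\mM=\mD/\mI,\qquad\mN=\mJ/\mI.$$
We identify $R\in\mN$ with the vector $R\varphi$, whose coordinates have degree $O(N)$. By Cramer's rule, finitely many elements of $\mN$ that are independent over $\F$ give vectors independent over $L$. Hence a finite-dimensional subspace $U\subset\mM$ determines a subbundle $\mathcal U\subset\mO_\Sigma^k$ with generic fibre $U\cap\mN$. We set
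$$h(U)=-\lim\frac{\deg\mathcal U}{dN},\qquad\text{so that}\quad0\le h(U)<\infty .$$

\begin{lemma}\label{height}
Let $U\subset U'\subset\mM$ be finite-dimensional, with $U+\mN=\mM$ and $n=\dim U'/U$. Let $\Lambda$ be a vector bundle on $\Sigma$ with generic fibre $U'/U$. For each $P$, suppose that $\Lambda_P$ has a submodule of colength at most $c_P$ whose elements are represented by operators in $\mJ$ regular at $P$. Then
$$h(U')-h(U)\le-\frac n2+\lim\frac{\sum_Pc_P-\deg\Lambda}{dN}.$$
\end{lemma}
\begin{proof}
The submodules define a bundle $\Lambda'$ of degree at least $\deg\Lambda-\sum c_P$. By \eqref{reg}, $\mathcal U'/\mathcal U$ contains $\Lambda'\otimes x^*\mO(N/2)$. Now compare degrees.
\end{proof}

Since $h\ge0$, the right-hand side cannot stay below a negative constant along an infinite chain of subspaces. We shall always use the lemma in this way.

In each step only finitely many small functions will occur. We call a place {\em exceptional} if it is ramified, lies over $\infty$, or is a zero or pole of one of the non-zero functions among them. At such places we use products of small operators with $R_1$ or $R_2$. The poles of these products are bounded by those of the small coefficients, because $R_1$ and $R_2$ have regular coefficients in $K(x)$. Clearing these poles contributes $o(N)$ to $\sum c_P$.

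\section{Characteristic directions}
\subsection{The symbol}

Let $F_m\subset\mM$ be the image of the operators of order $\le m$, and put $\gr_m=F_m/F_{m-1}$.

\begin{proposition}\label{symbol}
There are a binary form $\sigma(\xi,\zeta)$ of degree $\ell\ge1$ with small coefficients, and an integer $m_0\ge\ell+2$, such that
$$\gr_m=\F[\xi,\zeta]_m/\sigma\,\F[\xi,\zeta]_{m-\ell}\qquad(m\ge m_0).$$
\end{proposition}
\begin{proof}
Suppose $\mI=0$. Lemma \ref{local}(i) and Lemma \ref{height}, with $\Lambda=\mO[\xi,\zeta]_m$, give
$$h(F_m)-h(F_{m-1})\le2-\frac{m+1}2\qquad(m\ge2),$$
which is impossible. So the symbols of $\mI$ form a non-zero homogeneous ideal in two variables. In large degrees it agrees with the principal ideal of its greatest common divisor $\sigma$. The vectors $p,\pa_xp,\dots,\pa_x^{k-1}p$ are independent and $k\to\infty$. Hence $\mN$ has infinite dimension, and $\ell\ge1$.

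It remains to scale $\sigma$ so that it is small. Choose a basis of $F_{m_0-1}\cap\mN$, and lifts $e_1,\dots,e_\ell\in\mN$ of a basis of $\gr_{m_0}$. After clearing denominators, all are polynomial vectors of degree $O(N)$. Let $c$ be an integer with $\sigma(1,-c)\ne0$. The chosen basis and the vectors
$$(\pa_t+c\pa_x)^ie_\nu\qquad(0\le i\le m,\ 1\le\nu\le\ell)$$
form a basis of $F_{m_0+m}\cap\mN$. Differentiation does not raise degrees, so their exterior product has degree at most $C(m+1)N$, with $C$ independent of $m$.

For two such integers $c,c'$, the determinant of $(\zeta+c\xi)/(\zeta+c'\xi)$ on the finite scheme $\sigma=0$ is $\sigma(1,-c)/\sigma(1,-c')$. The two exterior products therefore have ratio
$$\bigl(\sigma(1,-c)/\sigma(1,-c')\bigr)^{m(m+1)/2}.$$
As $m$ is arbitrary, $\sigma(1,-c)/\sigma(1,-c')$ is small. Interpolation in $c$ shows that $\sigma/\sigma(1,-c')$ has small coefficients.
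\end{proof}

We now let $\Sigma$ be the cover that splits $\sigma$. It has bounded degree and $o(N)$ branch points. Write
$$\sigma=\xi^{\mu_0}\prod_{i\ge1}(\zeta+u_i\xi)^{\mu_i},\qquad D_i=\pa_t+u_i\pa_x,$$
where the $u_i$ are small and distinct. Let $W_i$ be the set of Weierstrass places at which $D_i$ is tangent, and put $\theta_i=\lim\sharp W_i/(dN)$. The $u_i$ take distinct values at almost all places, so $\sum\theta_i\le1$.

\subsection{The number of directions}

For a small vector field $D=\pa_t+u\pa_x$, let $\mM_D^b\subset\mM$ be the span of the operators $D^j\pa_x^i$ with $i\le b$ and $j\ge0$. It is the union of the spaces
$$U_m=F_b+DF_b+\dots+D^mF_b .$$
For $m\ge1$, the operator $D^m$ induces a linear surjection $\gr_b\to U_m/U_{m-1}$. The kernels increase with $m$, so $\dim U_m/U_{m-1}$ is eventually a constant $n(D,b)$.

\begin{proposition}\label{dichotomy}
We have $\mu_0=0$, and one of the following holds.
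\begin{enumerate}
\item[(A)] There is just one direction $D_1$, and $\mM_{D_1}^{m_0}$ has finite dimension.
\item[(B)] There are just two directions $D_1,D_2$, and $\theta_1=\theta_2=\frac12$. For all $b\ge m_0$ we have $n(D_1,b)=\mu_2$ and $n(D_2,b)=\mu_1$.
\end{enumerate}
\end{proposition}

The proof rests on the next estimate.

\begin{lemma}\label{orbit}
For every small $D=\pa_t+u\pa_x$ and $b\ge m_0$,
$$\mu_0+\sum_{D_i\ne D}\mu_i\ \le\ n(D,b)\ \le\ 2\sum_{D_i\ne D}\theta_i\min(2,\mu_i).$$
\end{lemma}
\begin{proof}
The map $(\zeta+u\xi)^m:\gr_b\to\gr_{b+m}$ factors through $U_m/U_{m-1}$. For large $m$ its rank is the left-hand side.

For the upper bound we apply Lemma \ref{height} to $U_{m-1}\subset U_m$, with $m\ge2$ large. Let $\Lambda$ be the image of the trivial bundle $\mO[\xi,\zeta]_b$. Then $\deg\Lambda\ge0$. We use the operators $D^mR$, where $R$ is a regular left multiple of $R_1$ or $R_2$ of order $b$.

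Let $P$ be non-exceptional. If it is not a Weierstrass place, then $c_P=0$. If it is, the colength is at most that of the ideal $(s\xi,(\zeta+\dot a\xi)^2,\sigma)$ in degree $b$. This equals $\min(2,\mu_i)$ if $P\in W_i$, and $0$ if $P$ lies in no $W_i$.

When $D$ itself is tangent at $P$, we can take $c_P=0$. Indeed, by Lemma \ref{local}(ii) with $X=\pa_x$, each generator of $\Lambda_P$ can be moved into $\mJ$ by subtracting a regular operator in $U_1\subset U_{m-1}$. Therefore
$$h(U_m)-h(U_{m-1})\le-\tfrac12n(D,b)+\sum_{D_i\ne D}\theta_i\min(2,\mu_i)$$
for all large $m$. The right-hand side must be non-negative.
\end{proof}

\begin{proof}(Proposition \ref{dichotomy})
If there were no $D_i$, Lemma \ref{orbit} with $D=\pa_t$ would give $\ell=\mu_0=0$. So we may number the directions with $\theta_1$ maximal. Then $\theta_i\le\frac12$ for $i\ge2$.

For $D=D_1$, the upper bound of Lemma \ref{orbit} is at most $\sum_{i\ge2}\mu_i$. Hence equality holds throughout, $\mu_0=0$, and $\theta_i=\frac12$ for each $i\ge2$. If there is no such $i$, we obtain (A). Otherwise there is exactly one, $\theta_1=\frac12$, and the same argument applies to $D_2$. This is (B).
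\end{proof}

\subsection{One direction}

\begin{proposition}\label{one}
Case (A) does not occur.
\end{proposition}
\begin{proof}
In this case $\Sigma=\PP^1$. Write $D=D_1=\pa_t+u\pa_x$. The vectors $y^{-1}D^j(D^2-q)z$, $j\ge0$, span a $D$-stable subspace of $K(x)^k$ of bounded dimension. Its annihilator is non-zero and $D$-stable, so its reduced echelon basis is killed by $D$. Hence there is a non-zero $c\in K(x)^k$ with
$$Dc=0,\qquad(D^2-q)(c\cdot z)=0.$$
No non-trivial $K$-combination of the forms $p_\nu\,dx/y$ is exact. By Ostrowski's theorem \cite{Os}, their primitives are then algebraically independent over $K(C)$. In particular $c\cdot z\ne0$.

At a Weierstrass place, $c\cdot z$ has half-integral order. If $u$ were regular there and $D$ not tangent, then $D^2-q$ would lower this order by exactly two. So $D$ is tangent at almost all Weierstrass places, and $D\log y$ is small. Now \eqref{small} applies to $y^{-1}(D^2-q)y$ and gives
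$$D^2z=qz.$$

At a point of $C$ with local parameter $\pi$, write $D=\pa_P+v\pa_\pi$. If a component of $Dz$ had a pole, then $v$ would have a pole, and so would that component of $D^2z=qz$. Since $z$ is regular, $Dz$ is regular everywhere. Thus
$$\pa_x(Dz)\,dx=\pa_t(p/y)\,dx+d(up/y)$$
is a vector of holomorphic forms. It represents the Gauss--Manin derivative of $p\,dx/y$. This contradicts (E1), since pullback by a non-constant map of curves is injective on $H^1(\mO)$.
\end{proof}

\section{Two directions}

We are now in case (B). Almost all Weierstrass places lie in exactly one of $W_1$, $W_2$. Put
\begin{equation}\label{kappa}
\delta=u_2-u_1,\qquad\kappa=D_1\log\delta-\pa_xu_1 .
\end{equation}
These functions are small, and $[D_1,D_2]=\kappa(D_2-D_1)$. Equivalently,
\begin{equation}\label{comm}
(D_1-\kappa)D_2=(D_2-\kappa)D_1 .
\end{equation}

\subsection{Transport equations}

\begin{proposition}\label{transport}
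For $i=1,2$ there is a small function $m_i$ such that
$$A_i=D_i\log f-m_i$$
vanishes at almost all places of $W_i$.
\end{proposition}
\begin{proof}
By symmetry we take $i=1$. The space $\mM^b_{D_1}$ is spanned by the $D_1^iD_2^j$ with $j\le b$, and $\mM_{D_2}^b$ by those with $i\le b$.

For $m\ge m_0$, the space $\gr_m$ is the direct sum of two parts, supported at $\zeta+u_1\xi=0$ and at $\zeta+u_2\xi=0$. Let $b\ge m_0$. Since $n(D_1,b)=\mu_2$, the map $U_m/U_{m-1}\to\gr_{b+m}$ for $D_1$ is, for large $m$, an isomorphism onto the second part. So in high degrees the symbols of $\mM^b_{D_1}$ form exactly the second part. Likewise those of $\mM^b_{D_2}$ form the first. Consequently:
\begin{itemize}
\item $\mM^b_{D_1}\cap\mM^{b'}_{D_2}$ has finite dimension for $b,b'\ge m_0$;
\item $\mM^{b+1}_{D_1}/\mM^b_{D_1}$ has finite dimension;
\item this quotient is non-zero, since otherwise $\mM^b_{D_1}=\mM$.
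\end{itemize}

Consider the linear surjection
$$\F[D_1]\longrightarrow\mM^b_{D_1}/\mM^{b-1}_{D_1},\qquad R\longmapsto D_2^bR .$$
It carries left multiplication by $D_1$ to the action of $D_1-b\kappa$. Its kernel is therefore a left ideal, and it increases with $b$. For large $b$ it is generated by a fixed monic operator $M$ of order $\mu\ge1$.

Fix $b'\ge\max(m_0,\mu+1,3)$ and put $B_b=\mM^b_{D_1}\cap\mM^{b'}_{D_2}$. For large $b$ we have
$$B_b/B_{b-1}=\F[D_1]/\F[D_1]M .$$
We apply Lemma \ref{height} to this quotient, with $\Lambda$ spanned by $1,D_1,\dots,D_1^{b'-1}$. It contains the trivial bundle spanned by $1,\dots,D_1^{\mu-1}$, and also $D_1^\mu$. Hence $\deg\Lambda$ is at least the degree of the common polar divisor of the coefficients of $M$.

The operators $D_2^{b-1}D_1^iR_1$ with $i<b'$ belong to $\mJ$ and to $B_b$. Their classes are $(D_1+\kappa)^i\circ(s/\delta)$, which are triangular in the powers of $D_1$. They show that the exceptional places, together with the Weierstrass places outside $W_1\cup W_2$, contribute $o(N)$.

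At the remaining places outside $W_1$ we have $c_P=0$, by Lemma \ref{local}(ii) with $D=D_2$ and $X=D_1$. At a non-exceptional $P\in W_1$, the classes just written span $s\Lambda_P$. There we may also use $D_2^bD_1^iQ$ for $i\le b'-3$, where
$$Q=(D_1+D_1\log y)^2-q\in\mJ$$
is regular at $P$. Let $c_P$ be the colength of the submodule spanned by all these classes. Then $c_P\le\min(2,\mu)$, and $c_P$ is independent of $b$. We conclude that
$$\frac\mu2+\lim\frac{\deg\Lambda}{dN}\ \le\ \lim\frac1{dN}\sum_{P\in W_1}c_P\ \le\ \frac12\min(2,\mu).$$

Hence $\mu\le2$, the operator $M$ is small, and $c_P=\mu$ at almost all $P\in W_1$. At these places the class of $Q$ lies in $s\Lambda_P$, and at almost all of them $M$ is regular. Since $D_1$ is tangent, $\mO_P[D_1]/(s)=K[\pa_t]$. So the reduction of $M$ is a right factor of the reduction of $Q$.

The latter has the form $(\pa_t+c)^2-q$ with $c\in K$, and is irreducible by (E3). Thus $\mu=2$ and $M\equiv Q\pmod s$. We take $m_1$ to be the coefficient of $D_1$ in $M$.
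\end{proof}

\subsection{The Euler--Poisson--Darboux equation}

Define
$$\Delta=(D_1-\kappa)D_2-\tfrac12A_1D_2-\tfrac12A_2D_1 .$$

\begin{proposition}\label{epd}
The function $A_1A_2$ is small and non-zero, the operator $y^{-1}\Delta y$ is small, and
\begin{equation}\label{liouville}
(D_1-\kappa)A_2=A_1A_2=(D_2-\kappa)A_1 .
\end{equation}
\end{proposition}
\begin{proof}
Apart from poles of total order $o(N)$, the function $A_1$ has only simple poles on $W_2$. It does have a pole at almost every place of $W_2$, and $A_2$ vanishes at almost every such place. The same holds with the indices exchanged. So $A_1A_2$ is small and non-zero.

By \eqref{comm}, $(D_1-\kappa)D_2\log f$ is regular at almost all places of both $W_1$ and $W_2$. Hence it is small, and so is $(D_1-\kappa)A_2-A_1A_2$. At almost all $P\in W_2$ we have $A_2\in s\mO_P$ and $A_1-(D_1s)/s\in\mO_P$, so this difference vanishes at $P$. It is therefore zero. Symmetry gives the other half of \eqref{liouville}.

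Finally,
\begin{align*}
y^{-1}\Delta y={}&(D_1-\kappa)D_2+\tfrac12m_1D_2+\tfrac12m_2D_1\\
&+\tfrac12\bigl((D_1-\kappa)D_2\log f\bigr)+\tfrac14(m_1m_2-A_1A_2),
\end{align*}
and all these coefficients are small.
\end{proof}

Let $V$ be the $k$-dimensional complex space spanned by the forms $p_\nu\,dx/y$. For a place $P$, let $S$ be the kernel of $\Delta$ on $\Omega((\pi^{1/2}))$.

\begin{proposition}\label{split}
For every $P$, the forms in $V$ that have a primitive $\varpi_1\alpha+\varpi_2\beta$ with $\alpha,\beta\in S$ make up a subspace $V'$ of codimension at most two.
\end{proposition}
\begin{proof}
We extend scalars to $\Omega$. Put $\tau=\varpi_2/\varpi_1$ and $\Delta'=[\Delta,\tau]$. Let $z$ now denote a $\C$-linear combination of the components of a local solution of \eqref{z}, and put $\gamma=\Delta(z/\varpi_1)$. It suffices to solve
\begin{equation}\label{beta}
\Delta\beta=0,\qquad\Delta'\beta=\gamma,
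\end{equation}
since then $\alpha=z/\varpi_1-\tau\beta$ satisfies $\Delta\alpha=0$.

We first check compatibility. Run Buchberger's algorithm on $y^{-1}\Delta y$ and $y^{-1}\Delta'y$ over the field of small functions. It gives finitely many small generators of their left syzygies. This finite computation is also valid for the individual curves. So the syzygies $R\Delta+R'\Delta'=0$ are generated by ones for which $y^{-1}R'y$ is small.

For such a syzygy, $R'\Delta\varpi_1^{-1}$ kills $\varpi_1$ because $\Delta1=0$. It kills $\varpi_2$ because $R'\Delta(\tau)=R'\Delta'1=-R\Delta1=0$. By \eqref{small} it kills $z$, that is, $R'\gamma=0$. Hence $\Delta\mapsto0$, $\Delta'\mapsto\gamma$ defines a homomorphism from the left ideal $(\Delta,\Delta')$ to
$$\mathcal R=\Omega((\pi^{1/2}))[\log\pi].$$

The symbols of $\Delta$ and $\Delta'$ are coprime, of degrees $2$ and $1$. So the quotient $\mathcal C$ by this ideal has dimension at most two. The obstruction to solving \eqref{beta} in $\mathcal R$ lies in $\mathrm{Ext}^1(\mathcal C,\mathcal R)$. This is the first de Rham cohomology of $\mathcal C^*\otimes\mathcal R$ for the derivations $\pa_\pi$ and $\pa_P$.

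By the formal classification of differential modules \cite[Chapter 3]{PS}, $\pa_\pi$ is surjective on $\mathcal C^*\otimes\mathcal R$. Indeed, it is bijective on the purely irregular part, and the regular part is an iterated extension of the modules generated by powers $\pi^c$. Its kernel has finite dimension over $\Omega$, and $\pa_P$ is surjective on this kernel by the choice of $\Omega$. So the obstruction vanishes.

If $\beta\in\mathcal R$ solves \eqref{beta}, then $\pa\beta/\pa(\log\pi)$ solves the homogeneous system. The latter has at most two independent solutions over $\C$. Thus $\beta$ can be taken free of logarithms on a subspace of $V$ of codimension at most two.
\end{proof}

\subsection{Residues}

We consider $1$-forms in the two variables $x,t$. Define $\eta_1,\eta_2$ by
$$\eta_1(D_1)=\eta_2(D_2)=0,\qquad\eta_1(D_2)=A_2,\qquad\eta_2(D_1)=A_1,$$
and put $\eta=\eta_1+\eta_2$. Equation \eqref{liouville} says that $d\eta_i=\eta\wedge\eta_i$. In particular $d\eta=0$, so the residue $r_P$ of $\eta(\pa_x)\,dx$ at $P$ lies in $\C$.

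Let $Z$ be the set of places at which both $D_1$ and $D_2$ are tangent. Such places are exceptional, so $\sharp Z=o(N)$.

\begin{proposition}\label{residue}
We have $\sum_{P\in Z}|r_P|\ge(1-o(1))\,dN$.
\end{proposition}
\begin{proof}
The form $\eta-d\log f$ has small coefficients. So $r_P=1$ at almost all Weierstrass places. By the residue theorem, it suffices to show that the residues outside $Z$ are integers whose negative parts have sum $o(N)$.

Suppose that $D_1$, say, is not tangent at $P$. Then $D_1=\pa_P+v\pa_\pi$ with $v^{-1}\in K[[\pi]]$. We can solve $D_1T=0$ recursively with $T\in t+\pi K[[\pi]]$. Write $\eta_1=g\,dT$. From $d\eta_1=\eta\wedge\eta_1$ and $d\eta=0$ we obtain
$$\eta=d\log g+c\,dT,\qquad D_1c=0.$$
The last equation forces $c$ to be regular. Hence $\eta(\pa_P)$ is regular and
$$r_P=\ord g=\ord\eta_1(\pa_P).$$
If $r_P<0$, it follows that $\eta_2(\pa_P)$ also has order $r_P$. But
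$$\eta_1(\pa_P)\,\eta_2(\pa_P)=-A_1A_2\,(u_1-\dot a)(u_2-\dot a)\,\delta^{-2}.$$
So $-2r_P$ is at most the sum of the pole orders at $P$ of the small functions $A_1A_2$, $u_1$, $u_2$ and $\delta^{-2}$. Summing over $P$ proves the claim.
\end{proof}

\subsection{Orders of vanishing}

\begin{proposition}\label{gaps}
Let $P\in Z$ and $r_P\ne0$. Then $V$ contains independent forms $\omega_1,\dots,\omega_{k-4}$ with
$$\ord_P\omega_i\ge\frac{(i-1)|r_P|}{12}-1 .$$
\end{proposition}

For the proof we examine the leading part of $\Delta$ at $P$. Write $D_i=\pa_P+v_i\pa_\pi$ with $v_i=c_i\pi+O(\pi^2)$. Formula \eqref{kappa}, written in the coordinates $(\pi,t)$, shows that $\kappa$ is regular. By \eqref{liouville}, so are
$$A_1=D_1\log A_2-\kappa,\qquad A_2=D_2\log A_1-\kappa.$$
Let $a_1,a_2,\kappa_0\in K$ be the values of $A_1,A_2,\kappa$ at $P$. If an element of $S$ has order $j$, its leading coefficient is killed by
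$$\Delta_j=(\pa_t+c_1j-\kappa_0-\tfrac12a_1)(\pa_t+c_2j)-\tfrac12a_2(\pa_t+c_1j)\ \in K[\pa_t].$$
Let $S_j\subset\Omega$ be the two-dimensional kernel of $\Delta_j$.

\begin{lemma}\label{hyper}
Suppose $r_P\ne0$. If $S_j\simeq H$ as $G$-modules, then $12j/r_P\in\Z$. For at most two such $j$ is $\tau$ a ratio of elements of $S_j$.
\end{lemma}
\begin{proof}
If $c_1=c_2$, then $\Delta_j$ has the right factor $\pa_t+c_1j$. By \eqref{liouville},
$$\Delta=(D_1-\kappa-\tfrac12A_1)(D_2-\tfrac12A_2)+\tfrac14A_1A_2,$$
so $\Delta_j$ is also reducible if $a_1a_2=0$. By (E3) we may assume $c_1\ne c_2$ and $a_1a_2\ne0$. Then $r_P=(a_2-a_1)/(c_2-c_1)$, so $a_1\ne a_2$.

Put $\lambda=a_1/a_2$. Reducing \eqref{liouville} modulo $\pi$ gives
$$\pa_t\log\lambda=a_2-a_1,\qquad\kappa_0=\pa_t\log(a_2-a_1).$$
Thus $\lambda$ is non-constant, and $\pa_t=(a_2-a_1)\vartheta$ with $\vartheta=\lambda\,d/d\lambda$. Replace $\pa_t$ by $\pa_t-c_1j$, which does not change ratios of solutions, and put $\nu=j/r_P$. Then $\Delta_j$ becomes $a_2^2(1-\lambda)$ times
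\begin{equation}\label{gauss}
\vartheta(\vartheta+\nu-\tfrac12)-\lambda(\vartheta+\nu)(\vartheta+\tfrac12).
\end{equation}
This is a hypergeometric operator with exponent difference $\frac12-\nu$ at $\lambda=0$. A non-constant ratio of solutions determines $(\frac12-\nu)^2$ through its Schwarzian derivative. This proves the second assertion.

If $S_j\simeq H$, the two differential modules are isomorphic over a finite extension of $\C(t)$ containing $\lambda$. By (E2), after conjugation the projective monodromy group of \eqref{gauss} is commensurable with $PSL_2(\Z)$. It therefore lies in the commensurator $PGL_2(\Q)$.

Let $\varepsilon=\exp\bigl(2\pi\sqrt{-1}(\frac12-\nu)\bigr)$ be the ratio of the eigenvalues of the monodromy at $\lambda=0$. Then $\varepsilon+\varepsilon^{-1}\in\Q$. Moreover $\varepsilon$ is a root of unity by quasi-unipotence. Hence $\varepsilon^{12}=1$, and $12\nu\in\Z$.
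\end{proof}

\begin{proof}(Proposition \ref{gaps})
Let $\widetilde V\subset H\otimes_\C S$ consist of the tensors $\varpi_1\otimes\alpha+\varpi_2\otimes\beta$ for which $\varpi_1\alpha+\varpi_2\beta$ is a primitive of a form in $V$. It maps onto the space $V'$ of Proposition \ref{split}. The group $G$ acts coefficientwise. The map is equivariant, and $G$ acts trivially on $V'$.

Filter $\widetilde V$ by the order in $\pi$, and give $V'$ the image filtration. A form in its $j$-th step has order at least $j-1$. The $j$-th graded piece of $V'$ is a trivial subquotient of $H\otimes S_j$.

If $S_j$ is reducible, the composition factors of $H\otimes S_j$ have dimension two. If $S_j$ is irreducible, the tensor product is semisimple, and its invariants are $\Hom_G(H,S_j)$. So each graded piece of $V'$ has dimension at most one, and is zero unless $S_j\simeq H$. By Lemma \ref{hyper}, the filtration has at least $k-2$ distinct jumps, all in $(r_P/12)\Z$.

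Suppose $j<0$ is a jump. A primitive of a holomorphic form has non-negative order. So the leading coefficient of a tensor of order $j$ lies in the kernel of the multiplication $H\otimes S_j\to\Omega$. Then $\tau$ is a ratio of elements of $S_j$, which happens for at most two jumps.

At least $k-4$ jumps are therefore distinct non-negative multiples of $|r_P|/12$. Choose one form for each.
\end{proof}

\begin{proof}(Theorem \ref{main})
The components of $p$ span a $k$-dimensional space of sections of $x^*\mO(N/2-2)$ on $\Sigma$. The genus $g_\Sigma$ is $o(N)$. By the Pl\"ucker formula, the total ramification weight of this linear series is
$$kd\,(N/2-2)+k(k-1)(g_\Sigma-1)=o(k^2N).$$

The order of a section at $P$ is at least the order of the corresponding form minus $d$. For any basis, the weight at $P$ is at least the sum of the orders minus $k(k-1)/2$. By Proposition \ref{gaps}, the weight at $P\in Z$ is thus at least
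$$\frac{(k-4)(k-5)}{24}\,|r_P|-k(d+1)-\frac{k(k-1)}2 .$$
Sum over $Z$, and use $\sharp Z=o(N)$ and Proposition \ref{residue}. The total weight is at least $(\frac1{24}-o(1))\,k^2dN$.

This contradiction excludes case (B). Case (A) was excluded by Proposition \ref{one}, so the sequence of \S 2.1 does not exist.
\end{proof}

\begin{remark}
Theorem \ref{main} also restricts the rational curves on the Kummer variety $E^k/\{\pm1\}$ when $j(E)$ is transcendental. For every $k$, each such curve lies in the image of a translate of an abelian subvariety of dimension at most $k_0$. Indeed, the normalization of its preimage in $E^k$ is a double cover of $\PP^1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ch} J.~Chen, {\em On the Coleman--Oort conjecture}, arXiv:2612.29287.

\bibitem{Da} G.~Darboux, {\em Le\c{c}ons sur la th\'eorie g\'en\'erale des surfaces}, II, Gauthier-Villars, 1889.

\bibitem{ES} T.~Ekedahl and J.-P.~Serre, {\em Exemples de courbes alg\'ebriques \`a jacobienne compl\`etement d\'ecomposable}, C. R. Acad. Sci. Paris {\bf 317} (1993).

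\bibitem{LZ} X.~Lu and K.~Zuo, {\em The Oort conjecture on Shimura curves in the Torelli locus of curves}, arXiv:1405.4751.

\bibitem{Mag} A.~R.~Magid, {\em The Picard--Vessiot closure in differential Galois theory}, Banach Center Publ. {\bf 58} (2002).

\bibitem{Man} Yu.~I.~Manin, {\em Rational points of algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 27} (1963).

\bibitem{Os} A.~Ostrowski, {\em Sur les relations alg\'ebriques entre les int\'egrales ind\'efinies}, Acta Math. {\bf 78} (1946).

\bibitem{Pa} J.~Paulhus, {\em Decomposing Jacobians of curves with extra automorphisms}, Acta Arith. {\bf 132} (2008).

\bibitem{Pi} G.~P.~Pirola, {\em Curves on generic Kummer varieties}, Duke Math. J. {\bf 59} (1989).

\bibitem{PS} M.~van der Put and M.~F.~Singer, {\em Galois theory of linear differential equations}, Springer, 2003.

\bibitem{RS} K.~Rubin and A.~Silverberg, {\em Rank frequencies for quadratic twists of elliptic curves}, Experiment. Math. {\bf 10} (2001).

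\bibitem{Sh} T.~Shioda, {\em Some remarks on elliptic curves over function fields}, Ast\'erisque {\bf 209} (1992).

\bibitem{St} P.~F.~Stiller, {\em The Picard numbers of elliptic surfaces with many symmetries}, Pacific J. Math. {\bf 128} (1987).

\bibitem{SV} K.-O.~St\"ohr and J.~F.~Voloch, {\em Weierstrass points and curves over finite fields}, Proc. London Math. Soc. {\bf 52} (1986).

\bibitem{TS} J.~Tate and I.~R.~Shafarevich, {\em The rank of elliptic curves}, Dokl. Akad. Nauk SSSR {\bf 175} (1967).

\bibitem{U1} D.~Ulmer, {\em Elliptic curves with large rank over function fields}, Ann. of Math. {\bf 155} (2002).

\bibitem{U2} D.~Ulmer, {\em Elliptic curves over function fields}, in: Arithmetic of $L$-functions, IAS/Park City Math. Ser. {\bf 18}, AMS, 2011.

\end{thebibliography}

\end{document}
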